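\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathcal R}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Zariski dense solutions of the Deligne-Simpson problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine when the Deligne-Simpson problem for $GL_n(\CC)$ has a
solution generating a Zariski dense subgroup modulo scalars, in the case
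when the expected dimension of the moduli space is at least $4$. We also
show that the $(2,3,7)$ triangle group has a nonrigid Zariski dense
representation in $PGL_n(\CC)$ exactly when $n\ge 8$.
\end{abstract}

\maketitle

\section{Introduction}

The Deligne-Simpson problem asks which conjugacy classes
$C_1,\dots,C_k\subset GL_n(\CC)$ contain an irreducible tuple of matrices
with product $1$. Its study was begun by Simpson \cite{Si2}.
Crawley-Boevey \cite{CB} conjectured an answer in terms of a Kac-Moody root
system. His condition was proved sufficient by Crawley-Boevey and Shaw
\cite{CBS}, and necessary by Crawley-Boevey and Hubery \cite{CBH} and by
Shu \cite{Sh}. This answer does not describe the group which the matrices
generate. For monodromy problems, and for the construction of finite simple
quotients of Fuchsian groups, one needs this group to be as large as
possible.

In this paper, we ask when there is a solution generating a group whose
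Zariski closure contains $SL_n$. There is a classical obstruction. Scott's
formula \cite{Sc}, applied to the symmetric or the exterior square, may
force every irreducible solution to preserve a bilinear form. It has long
been used to show that certain groups are not Hurwitz groups
\cite{DTZ},\cite{TV}. We prove that there is no other obstruction when the
moduli space has dimension at least $4$ (theorem~\ref{main} below). The
eigenvalues and the Jordan forms are arbitrary. When the obstruction is
present, we show that some solution fills up the whole orthogonal or
symplectic group.

The bound $4$ is sharp. In dimension $2$ we prove the criterion under two
extra assumptions (theorem~\ref{two}). We do not treat the remaining
two-dimensional cases, nor the rigid case. Earlier results on the group
concern special situations: hypergeometric tuples \cite{BH}, Hitchin
components of orbifolds \cite{ALS}, and tuples with no condition on the
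product \cite{BGG}. The closest work is that of Larsen, Lubotzky and Marion
\cite{LLM1},\cite{LLM2}. They found nonrigid dense representations of
triangle groups outside a table of undecided cases of small rank. We decide
all the cases of type $A$ for the $(2,3,7)$ group (corollary~\ref{hur}). We
know of no earlier criterion for general conjugacy classes.

Oblomkov and Stoica \cite{OS}
regarded the representations of a double affine Hecke algebra as solutions
of a Deligne-Simpson problem, and controlled them by a dimension count
based on the trace pairing. A similar count appears twice below. For matrices, it
shows that the Lie algebra of the generic group acts irreducibly. For
spectral sheaves, it shows that the characteristic polynomials of the
corresponding Higgs fields fill an open part of an affine space. Going to
infinity along a line in this space, we find an element of the Lie algebra
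to which theorems of Kostant and Gabber from \cite{Ka} apply.

\section{The group of a solution}

We work over $\CC$. Fix $n\ge3$, $k\ge 3$, $V=\CC^n$ and conjugacy classes
$C_1,\dots,C_k\subset GL(V)$.

\begin{defi}
A solution is a tuple $A=(A_1,\dots,A_k)$ with $A_i\in C_i$ and
$A_1\cdots A_k=1$. Its group $G_A$ is the Zariski closure of the group
generated by the $A_i$ and the scalars. The solution is irreducible if
$G_A$ acts irreducibly on $V$, and dense if $G_A=GL(V)$.
\end{defi}

Thus $A$ is dense iff the closure of $\langle A_1,\dots,A_k\rangle$
contains $SL(V)$.

For an invertible matrix $B$, let $m(B)$ be the vector whose coordinate
$(\xi,l)$ is the number of Jordan blocks of $B$ with eigenvalue $\xi$ and
size at least $l$. It is additive in direct sums, and the centralizer of
$B$ has dimension $|m(B)|^2$, the square of its Euclidean norm. Define the
integer $p$ by
$$2p-2=(k-2)n^2-\sum_i|m(C_i)|^2.$$
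We call a class $C$ \emph{symmetric} if $\zeta C=C$ for some scalar
$\zeta\ne1$.

\subsection{Deformations}
Choose distinct points $x_1,\dots,x_k\in\PP^1$ and let
$j:U\to\PP^1$ be their complement. A solution makes $V$ a local system on
$U$. For a local system $M$ put $h^i(M)=\dim H^i(\PP^1,j_*M)$. The numbers
$h^0(M)$ and $h^2(M)$ are the dimensions of the invariants in $M$ and in
$M^*$. The space $H^1(\PP^1,j_*M)\subset H^1(U,M)$ consists of the classes
of parabolic cocycles, that is, of cocycles which are coboundaries near
each puncture. Scott's formula \cite{Sc} reads
\begin{equation}\label{scott}
\eps(M):=(k-2)\dim M-\sum_i\dim M^{A_i}=h^1(M)-h^0(M)-h^2(M),
\end{equation}
where $M^{A_i}$ is the fixed space of the monodromy around $x_i$.

Let $\RR$ be the variety of irreducible solutions. At an irreducible tuple,
the differential of the product map $\prod C_i\to GL(V)$ has rank $n^2-1$.
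This is the trace pairing computation of \cite[Proposition 1]{OS}, which
works for any $k$. Hence $\RR$ is smooth, and its tangent vectors are the
parabolic cocycles with values in $\End V$. By (\ref{scott}), the moduli
space $\RR/PGL(V)$, if nonempty, has dimension $h^1(\End V)=2p$.

\subsection{Generic groups}
We do not use the irreducibility of $\RR$, on which see \cite{Sh2}.

\begin{lem}\label{gen}
For each irreducible component $\RR'$ of $\RR$ there is a solution
$A\in\RR'$, with group $G=G_A$ and Lie algebra $\g$, such that
$h^1(\End V/\g)=0$ and the group of every solution in $\RR'$ is conjugate
to a subgroup of $G$.
\end{lem}

We call $G$ the \emph{generic group} of $\RR'$.

\begin{proof}
The groups of irreducible solutions are reductive. There are countably many
conjugacy classes of reductive subgroups $H\subset GL(V)$, and for each of
them the map $H^k/\!/H\to GL(V)^k/\!/GL(V)$ is finite \cite{Vi},\cite{Ma}.
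So the set $\RR_H$ of solutions in $\RR'$ which can be conjugated into $H$
is closed. Call $A\in\RR'$ very general if it lies in no $\RR_H\neq\RR'$.
For such $A$ we have $\RR_{G_A}=\RR'$. In particular, all very general
solutions have the same group $G$, up to conjugacy.

The conjugation map $GL(V)\times(\RR'\cap G^k)\to\RR'$ is onto. By generic
smoothness it is submersive at some point $(1,A)$ with $A$ very general.
Then $G_A=G$, and every parabolic cocycle in $\End V$ is the sum of a
coboundary and a cocycle in $\g$. Since $\g$ is a direct summand of
$\End V$, we get $h^1(\End V/\g)=0$.
\end{proof}

\subsection{Higgs fields}\label{higgs}
Let $K$ be the canonical bundle of $\PP^1$ and $S=x_1+\dots+x_k$. Write
each $\xi\in\CC^*$ as
$$\xi=\exp\bigl(-2\pi\sqrt{-1}\,(\tau(\xi)+\mu(\xi))\bigr),\qquad
0\le\tau(\xi)<1,\quad \mu(\xi)\in\sqrt{-1}\,\mathbb R.$$
A \emph{Higgs bundle of type $C$} is a rank $n$ bundle $E$ on $\PP^1$ with
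a map $\phi:E\to E\otimes K(S)$ and, in each fibre $E_{x_i}$, a decreasing
flag with increasing weights in $[0,1)$ which is preserved by the residue
of $\phi$. We require that each Jordan block of $C_i$ with eigenvalue $\xi$
correspond to a Jordan block of the residue, of the same size and with
eigenvalue $\mu(\xi)$, on the graded piece of weight $\tau(\xi)$. The
parabolic degree is $\deg E$ plus the sum of the weights, counted with
multiplicity. The bundle is \emph{stable} if its parabolic degree is $0$
and all its proper nonzero $\phi$-invariant subbundles have negative
parabolic degree.

We use Simpson's correspondence \cite{Si1} for local systems with trivial
filtrations, after multiplying the Higgs field by $2$. It gives the
following.
\begin{itemize}
\item Irreducible solutions up to conjugacy are in bijection with stable
Higgs bundles of type $C$ up to isomorphism.
\item The local system $V$ and the bundle $E$ have the same underlying
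smooth bundle over $U$, and every local subsystem of $\End V$ is preserved
by $\ad\phi$.
\end{itemize}
We fix a trivialization of $K$ over $U$, so that $\phi(x)$ is an
endomorphism for $x\in U$.

\section{Classification of the dense solutions}

\subsection{The root system}\label{roots}
Let $\xi_{i1},\dots,\xi_{iw_i}$ be the roots of the minimal polynomial of
$C_i$, repeated with multiplicity, in any order. If $\xi_{ij}$ is the
$l$-th occurrence of $\xi$ in this list, let $m_{ij}$ be the coordinate
$(\xi,l)$ of $m(C_i)$. Consider the star-shaped graph whose $i$-th leg has
$w_i-1$ vertices besides the centre. A vector $\beta$ in its root lattice
has coordinates $\beta_0$ at the centre and $\beta_{ij}$, $0<j<w_i$, on the
legs. We put $\beta_{i0}=\beta_0$, $\beta_{iw_i}=0$ and
$$\xi^{[\beta]}=\prod_{i,j}\xi_{ij}^{\beta_{i,j-1}-\beta_{ij}},\qquad
2p(\beta)-2=(k-2)\beta_0^2-\sum_{i,j}(\beta_{i,j-1}-\beta_{ij})^2.$$
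The classes $C_i$ define a vector $\alpha$ with
$\alpha_{i,j-1}-\alpha_{ij}=m_{ij}$. It has $\alpha_0=n$ and $p(\alpha)=p$.

Let $\Sigma$ be the set of positive roots $\beta$ with $\xi^{[\beta]}=1$
such that $p(\beta)>\sum p(\beta^{(t)})$ whenever $\beta$ is a sum of two
or more positive roots $\beta^{(t)}$ with $\xi^{[\beta^{(t)}]}=1$. The
theorem of \cite{CBS},\cite{CBH},\cite{Sh} states that $\RR\ne\emptyset$
iff $\alpha\in\Sigma$.

\subsection{}\label{forms}
To state our result we need two more families of numbers. For
$\psi=(\psi_1,\dots,\psi_k)\in(\CC^*)^k$ with $\prod\psi_i=1$, regarded as
a local system of rank $1$, put
$$s_+(\psi)=\eps(S^2V\otimes\psi),\qquad
s_-(\psi)=\eps(\Lambda^2V\otimes\psi).$$
These numbers are computed from the classes $C_i$ alone. If $s_+(\psi)<0$
(respectively $s_-(\psi)<0$), then by (\ref{scott}) every irreducible
solution preserves, up to scalars, a nondegenerate symmetric (respectively
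alternating) form, and $V\otimes\psi\cong V^*$. So when
$\RR\neq\emptyset$, only the finitely many $\psi$ with
$\psi_iC_i=C_i^{-1}$ for all $i$ can give a negative value.

\subsection{Classification}

\begin{thm}\label{main}
Suppose that $p\ge2$.
\begin{itemize}
\item There is a dense solution iff $\alpha\in\Sigma$ and
$s_+(\psi)\ge0$, $s_-(\psi)\ge0$ for all $\psi$.
\item If $\alpha\in\Sigma$ and some $s_+(\psi)$ (respectively $s_-(\psi)$)
is negative, then the group of every irreducible solution lies in an
orthogonal (respectively symplectic) similitude group. For some solution it
contains $SO(V)$ (respectively $Sp(V)$).
\end{itemize}
\end{thm}

\begin{thm}\label{two}
Suppose that $p=1$, that the $m_{ij}$ have no common divisor, and that at
most one class $C_i$ is symmetric. Then the first statement of
theorem~\ref{main} holds, except possibly when $n=9$ and there is an
irreducible solution whose group has Lie algebra
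$\CC\oplus\mathfrak{sl}_3\oplus\mathfrak{sl}_3$ and interchanges the two
simple ideals.
\end{thm}

Some assumption is needed for $p=1$. Take $n=k=3$ and let each $C_i$ have
the three cube roots of unity as eigenvalues. The solutions are
representations of the virtually abelian group $\ZZ^2\rtimes\ZZ/3$, so none
is dense. A general one is irreducible and not self-dual up to a twist, so
all the inequalities hold.

The proofs rest on three lemmas. The first two are proved in
sections~\ref{sirr}--\ref{slin}. In both of them we assume that
$\RR\ne\emptyset$ and that the hypotheses of one of the two theorems hold.

\begin{lem}\label{irr}
The Lie algebra of each generic group $G$ acts irreducibly on $V$. If
$p=1$, then $G$ preserves no decomposition $V=V_1\otimes V_2$ with
$\dim V_1,\dim V_2\ge2$.
\end{lem}

\begin{lem}\label{line}
There are a point $x_0\in U$, an integer $b$ with $2\le b\le n$, a monic
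polynomial $P(y)$ of degree $n$ and a polynomial $Q(y)$ of degree $n-b$
with the following property. For all but finitely many $c\in\CC$, the
polynomial $P+cQ$ is the characteristic polynomial of $\phi(x_0)$ for some
stable Higgs bundle of type $C$. If $p\ge2$, one can take $b\ne6$.
\end{lem}

The third lemma is the Lie-theoretic part of the computation of
differential Galois groups in \cite{Ka}. We call $\mathfrak{sl}(V)$,
$\mathfrak{so}(V)$ and $\mathfrak{sp}(V)$ classical. We call the following
subalgebras exceptional:
\begin{itemize}
\item $\g_2$, for $n=7$;
\item $\mathfrak{so}_7$ in the spin representation, $\mathfrak{sl}_3$ in
the adjoint representation, and $\mathfrak{sl}_2^{\oplus3}$,
$\mathfrak{sl}_2\oplus\mathfrak{sp}_4$,
$\mathfrak{sl}_2\oplus\mathfrak{sl}_4$, for $n=8$;
\item $\mathfrak{sl}_3\oplus\mathfrak{sl}_3$, for $n=9$.
\end{itemize}
The direct sums act on the tensor product of the standard representations.

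\begin{lem}\label{katz}
Let $\s\subset\mathfrak{sl}(V)$ be an irreducible semisimple subalgebra.
Suppose that it contains a semisimple element $h$ with characteristic
polynomial $y^{n-b}(y^b-1)$, $b\ge2$. Then $\s$ is classical, or $b=6$ and
$\s$ is exceptional.
\end{lem}

\begin{proof}
By \cite[Theorem 1.2]{Ka}, $\s$ is classical if it contains
$\diag(1,-1,0,\dots,0)$. By \cite[Theorem 1.3]{Ka}, it is classical or
exceptional if $n\ge7$ and it contains all the matrices
$\diag(u,v,u+v,-u,-v,-u-v,0,\dots,0)$.

We produce such elements by Gabber's torus trick. Let $\Lambda$ be the
spectrum of $h$, and let $g$ be a function on $\Lambda$ such that
$g(\lambda_1)-g(\lambda_2)$ depends only on $\lambda_1-\lambda_2$. Then
$\ad g(h)$ is a polynomial in $\ad h$, so $g(h)$ normalizes $\s$. If it has
trace zero, it therefore lies in $\s$.

Two different ordered pairs of distinct points of $\Lambda$ have the same
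difference in only two situations. Either they are $(\lambda_1,\lambda_2)$
and $(-\lambda_2,-\lambda_1)$, which forces $b$ to be even. Or $n>b$,
$6\mid b$, and the points lie among the centre and the vertices of a
regular hexagon in $\Lambda$. If $b$ is odd, any $g$ is allowed. If $b$ is
even and the second situation does not occur, any odd function is allowed.
In both cases we obtain $\diag(1,-1,0,\dots,0)$. In the remaining case we
may take $g$ to be any real-linear function on the sixth roots of unity,
extended by zero. This gives the second family of matrices. If $\s$ is
exceptional then $n\le9$, so $b=6$.
\end{proof}

\begin{proof}[Proof of theorems~\ref{main} and \ref{two}]
For a dense solution, $S^2V\otimes\psi$ and $\Lambda^2V\otimes\psi$ are
irreducible of dimension greater than $1$. So the inequalities are
necessary by (\ref{scott}). From now on let $\alpha\in\Sigma$, so that
$\RR\neq\emptyset$.

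By Lemma~\ref{irr}, the Lie algebra of each generic group is
$\g=\CC\oplus\s$ with $\s$ semisimple and irreducible. Hence $\g$ is its
own normalizer in $\End V$. For any solution in the corresponding
component, a conjugate of $\g$ is a local subsystem of $\End V$. By
section~\ref{higgs}, $\phi(x_0)$ normalizes its fibre, so $\phi(x_0)$ is
conjugate to an element of $\g$.

There are finitely many components. So for one of them, infinitely many of
the polynomials $P+cQ$ of Lemma~\ref{line} lie in the set $Z$ of
characteristic polynomials of elements of $\g$. This set is Zariski closed,
being the image of a Cartan subalgebra under a finite map. Hence it
contains $P+cQ$ for all $c$. It is also stable under rescaling the roots,
so it contains
$$\lim_{t\to0}\,t^n(P+t^{-b}Q)(y/t)=y^{n-b}(y^b+a),\qquad a\ne0.$$
As $b\ge2$, a multiple of the corresponding element of the Cartan
subalgebra lies in $\s$ and satisfies the assumption of Lemma~\ref{katz}.
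So $\s$ is classical, or $p=1$ and $\s$ is exceptional. Together with
section~\ref{forms}, this proves the second statement of
theorem~\ref{main}.

Suppose now that all $s_\pm(\psi)$ are nonnegative. We claim that $\s$
preserves no nonzero bilinear form. Such a form would be unique up to a
scalar, hence symmetric or alternating, and preserved by $G$ up to scalars.
Let $M\subset\End V$ be the space of self-adjoint operators. It is
isomorphic to $S^2V\otimes\psi$ or $\Lambda^2V\otimes\psi$ for some $\psi$.
For the solution of Lemma~\ref{gen}, $M$ is the sum of the trivial local
system and a summand of $\End V/\g$. So $h^1(M)=0$ and $h^0(M)=h^2(M)=1$.
This gives $\eps(M)=-2$, a contradiction.

Thus $\s=\mathfrak{sl}(V)$, or else $p=1$ and $\s$ is
$\mathfrak{sl}_2\oplus\mathfrak{sl}_4$ or
$\mathfrak{sl}_3\oplus\mathfrak{sl}_3$. In the last two cases $G$ must
interchange the simple ideals, since otherwise it would preserve a tensor
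decomposition, contrary to Lemma~\ref{irr}. This leaves only the exception
stated in theorem~\ref{two}.
\end{proof}

\subsection{The Hurwitz group}
Let
$$T=\langle a_1,a_2,a_3\mid a_1^2=a_2^3=a_3^7=a_1a_2a_3=1\rangle.$$
By \cite{LLM1}, a Zariski dense representation $T\to PGL_n(\CC)$ with
$H^1(T,\mathfrak{sl}_n)\ne0$ exists iff $T$ is saturated with finite
quotients of type $A_{n-1}$. Saturation implies that, for a set of primes
$\ell$ of positive density, all the groups $PSL_n(\ell^j)$ are quotients of
$T$. The range $6\le n\le20$ is left open in \cite{LLM2}. For $n\le7$ the
subgroups in question were studied in \cite{TV}.

\begin{cor}\label{hur}
For $n\ge2$, the group $T$ has a Zariski dense representation in
$PGL_n(\CC)$ with $H^1(T,\mathfrak{sl}_n)\ne0$ iff $n\ge8$.
\end{cor}

\begin{proof}
Projective representations of $T$ come from solutions with
$A_1^2=A_2^3=1$ and $A_3^7=\lambda^7$ for a scalar $\lambda$. For an
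irreducible one, $\dim H^1(T,\mathfrak{sl}_n)=2p$. Given $n$, the number
$p$ takes its largest value $p_n$ exactly when the multiplicities are
\emph{balanced}. This means that for each $A_i$ the multiplicities of its
$2$, $3$ or $7$ possible eigenvalues differ by at most $1$.

The Fuchsian embedding of $T$ gives an irreducible solution $\Sym^{n-1}$
with balanced multiplicities. In particular, the balanced vector $\alpha$
is a root. For this solution $\End V=\bigoplus_{j<n}\Sym^{2j}$, and the
self-adjoint operators form the summands with even $j$. We have
$$\eps_j:=\eps(\Sym^{2j})=2\bigl(j-1-\lfloor j/2\rfloor-\lfloor
j/3\rfloor-\lfloor j/7\rfloor\bigr).$$
Thus $\eps_0=-2$, and $\eps_j\ge0$ for $j\ge1$ by (\ref{scott}). For
$1\le j\le20$ we have $\eps_j=2$ if $j\in\{5,11,13,17,19,20\}$ and
$\eps_j=0$ otherwise. Also $2p_n=\eps_1+\dots+\eps_{n-1}$.

If $n\le5$ then $p_n=0$. If $n=6,7$, then $p>0$ forces balanced
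multiplicities, and the determinant condition fixes the classes up to a
twist by a local system of rank $1$. So we may take the classes of
$\Sym^{n-1}$. One of the numbers $s_\pm(\psi)$ is then the sum of the
$\eps_j$ over even $j<n$, which is $-2$. Hence no solution is dense. If
$n\ge21$, this sum is nonnegative. So are all the other $s_\pm(\psi)$,
because $\Sym^{n-1}$ has only one semi-invariant form up to a scalar. Then
theorem~\ref{main} applies.

Let $8\le n\le20$. We take balanced multiplicities, with two exceptions.
For $n=12$ the multiplicities of $A_2$ are $(5,4,3)$, and for $n=14$ those
of $A_3$ are $(3,2,2,2,2,2,1)$. In these two cases, if the largest
multiplicities are listed first, the reflection at the centre takes
$\alpha$ to a balanced vector for $n-1$. So $\alpha$ is always a root. The
condition $\xi^{[\alpha]}=1$ prescribes $\lambda^n$. Among its solutions we
choose one for which the order $o$ of $\lambda^{42}$ is largest. Solving
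prime by prime, one finds:
$$\begin{array}{c|ccccccccccccc}
n&8&9&10&11&12&13&14&15&16&17&18&19&20\\ \hline
p&1&1&1&1&1&2&2&3&3&3&4&4&5\\
o&4&3&10&11&6&13&14&5&8&17&6&19&10
\end{array}$$

Let $\beta$ be a positive root with $\xi^{[\beta]}=1$. Then $\beta_0>0$,
since the eigenvalues on each leg are distinct. Moreover $o\mid\beta_0$ and
$p(\beta)\le p_{\beta_0}$. For $n\ne9,12$, every partition of $n$ into two
or more multiples $n_t$ of $o$ satisfies $\sum p_{n_t}<p$. So
$\alpha\in\Sigma$. For $n=9,12$ we must also exclude a summand with
$\beta_0=6$ and $p(\beta)=1$. Such a root is balanced. The $3$-primary part
$\lambda_3$ of $\lambda$ has order $9$, so the $3$-primary part of
$\xi^{[\beta]}$ is $\lambda_3^6\ne1$. Hence $\alpha\in\Sigma$ here too.

The equalities $\psi_iC_i=C_i^{-1}$ would give $\lambda^{84}=1$, whereas
$o\ge3$. So all $s_\pm(\psi)$ are nonnegative. For $n\ge13$ we conclude by
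theorem~\ref{main}. For $n\le12$ the matrix $A_3$ has a simple eigenvalue
and at most one class is symmetric, so theorem~\ref{two} applies. Its
exceptional case does not occur, because $T$ has no subgroup of index $2$.
\end{proof}

\subsection{Irreducibility of the generic Lie algebra}\label{sirr}

\begin{proof}[Proof of Lemma~\ref{irr}]
Take the solution $A$ of Lemma~\ref{gen} and put
$\eps=\eps(\End V)=2p-2\ge0$. If $M$ is a $G$-submodule with
$\g\subset M\subset\End V$, then $h^1(M)=2p$ and $h^0(M)=h^2(M)=1$. So
$\eps(M)=\eps$.

Suppose first that $V=V_1\oplus\dots\oplus V_d$, where $d\ge2$ and $G$
permutes the summands transitively. Then $M=\bigoplus\End V_a$ contains
$\g$ and has dimension $n^2/d$. Fix $i$, and let $d_1,\dots,d_r$ be the
lengths of the cycles of $A_i$ on the set of summands. Let $B_t$ be the
restriction of $A_i$ to the sum of the spaces in the $t$-th cycle, and
$B_t'$ the restriction of $A_i^{d_t}$ to one of these spaces. Each Jordan
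block of $B'_t$ gives $d_t$ Jordan blocks of $B_t$ of the same size, one
for each $d_t$-th root of its eigenvalue. Hence
$|m(B_t)|^2=d_t|m(B_t')|^2$. By the triangle and Cauchy-Schwarz
inequalities,
$$|m(A_i)|^2\le\Bigl(\sum_t\sqrt{d_t}\,|m(B'_t)|\Bigr)^2\le
d\sum_t|m(B_t')|^2=d\,\dim M^{A_i}.$$
Summing over $i$, we get $\eps\ge d\,\eps(M)=d\,\eps$. So $p=1$ and
equality holds for every $i$. Then $m(A_i)$ is proportional to each
$m(B_t)$, and $C_i$ is symmetric whenever some $d_t>1$. At least two of the
$A_i$ permute the summands nontrivially. This contradicts the hypothesis.

Next, suppose that $G$ preserves a decomposition $V=V_1\otimes V_2$ with
$r=\dim V_2\ge2$ and $h^1(\End V_1)=2p$. Then $\eps(\End V_1)=\eps$. Write
$A_i=B\otimes B'$, and let $\lambda_1,\dots,\lambda_r$ be the eigenvalues
of $B'$. The matrix $\bigoplus\lambda_tB$ lies in the closure of $C_i$, so
$$|m(A_i)|^2\le\Bigl|\sum_tm(\lambda_tB)\Bigr|^2\le r^2|m(B)|^2.$$
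Summing over $i$, we get $\eps\ge r^2\eps$. Again $p=1$ and equality holds
throughout. The matrices $\lambda_tB$ are then all conjugate, so $C_i$ is
symmetric unless the $\lambda_t$ coincide. If they coincide and $B'$ is not
scalar, then $A_i$ has a longer Jordan block than $B$, and the first
inequality is strict. Thus $C_i$ is symmetric whenever $B'$ is not scalar.
This happens for at least two $i$, since $V_2$ is an irreducible projective
representation. We have a contradiction once more.

Now apply Clifford's theorem to the identity component of $G$. By the first
step, $V$ is isotypic under it. So $G$ preserves a decomposition
$V=V_1\otimes V_2$ in which $\g\subset\End V_1$ acts irreducibly on $V_1$.
Then $h^1(\End V_1)=2p$, and the second step gives $\dim V_2=1$.

Finally, let $p=1$ and let $V=V_1\otimes V_2$ be any decomposition
preserved by $G$. Since $\g\subset\End V_1+\End V_2$, we have
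$h^1(\End V_1)+h^1(\End V_2)=2$. Both terms are even, by (\ref{scott}) and
because conjugacy classes have even dimension. So one of them equals $2$,
and by the second step the other factor has dimension $1$.
\end{proof}

\subsection{Spectral sheaves}
We interpret Higgs bundles as sheaves on a symplectic surface. Versions of
this construction appear in \cite{Ra},\cite{DDP},\cite{LL}. We give a proof
because we need all eigenvalues and all Jordan forms.

Put $\tau_{ij}=\tau(\xi_{ij})$ and $\mu_{ij}=\mu(\xi_{ij})$, and order each
list so that $\tau_{i1}\le\dots\le\tau_{iw_i}$. Compactify the total space
of $K(S)$ to a ruled surface by adding a section $\sigma_\infty$. Let
$\sigma$ be the class of the zero section and $f$ the class of a fibre.
Near $x_i$ we use coordinates $(t,u)$, where $t$ is an affine coordinate
vanishing at $x_i$ and $(t,u)$ stands for the form $u\,dt/t$.

For each $i$, and for $j=1,\dots,w_i$ in turn, blow up the point
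$u=\mu_{ij}$ on the strict transform of the fibre over $x_i$. Let $X$ be
the resulting rational surface, and $e_{ij}$ the total transform of the
corresponding exceptional curve. Remove from $X$ the section
$\sigma_\infty$ and the strict transforms of the $k$ fibres. The remaining
surface $\pi:Y\to\PP^1$ carries the nowhere vanishing form
$du\wedge dt/t$.

By a \emph{sheaf} we now mean a coherent sheaf on $X$ supported in $Y$. Its
\emph{support} is the associated one-cycle, and $[F]$ is the class of this
cycle. Since $K_X$ is trivial on $Y$,
$$\Ext^l(F,F')^*=\Ext^{2-l}(F',F),\qquad \chi(F,F')=-[F]\cdot[F'].$$
For a real divisor class $\theta$ put $\deg_\theta F=\chi(F)+\theta\cdot[F]$.
A nonzero sheaf $F$ is \emph{$\theta$-stable} if $\deg_\theta F=0$ and
$\deg_\theta F'<0$ for all proper nonzero subsheaves $F'$. Such a sheaf is
pure of dimension one. A nonzero map between $\theta$-stable sheaves is an
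isomorphism. Set
$$\gamma=n\sigma-\sum m_{ij}e_{ij},\qquad
\vartheta=-f+\sum\tau_{ij}e_{ij}.$$
As $\sigma^2=k-2$, we have $\gamma^2=2p-2$.

\begin{prop}\label{spec}
Stable Higgs bundles of type $C$ correspond to $\vartheta$-stable sheaves
of class $\gamma$. Over $U$, the support of the sheaf is the divisor of the
characteristic polynomial of the Higgs field.
\end{prop}

\begin{proof}
Write $\deg$ for $\deg_\vartheta$. The complete curves in the fibres of
$\pi$ are the $(-2)$-curves $e_{ij}-e_{ij'}$, where $j<j'$ are consecutive
occurrences of one value of $\mu_{ij}$. Let $\rho:Y\to Y_0$ contract them.
The surface $Y_0$ is affine over $\PP^1$, and near $x_i$ it has the
equation $ts=\prod_j(u-\mu_{ij})$.

Put $D_{ij}=e_{i1}+\dots+e_{ij}$ and
$\mathcal N=\OO\oplus\bigoplus_{i,\,0<j<w_i}\OO(D_{ij})$. On each contracted
chain, $\OO(-D_{ij})$ has degree $1$ on at most one curve and degree $0$ on
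the others. Each contracted curve has degree $1$ for some $(i,j)$. So
$\mathcal N^*$ is relatively globally generated, with relatively ample
determinant, and $R^1\rho_*\mathcal N=0$. Under these conditions
\cite[Section 3]{VdB} shows that $R\pi_*\mathcal Hom(\mathcal N,-)$ is a
derived equivalence from $Y$ to the sheaf of algebras
$\mathcal A=\pi_*\mathcal End\,\mathcal N$. Under it, the modules over
$\mathcal A$ are the complexes with $H^0\in\mathcal T$,
$H^{-1}\in\mathcal F$ and no other cohomology. Here
$(\mathcal T,\mathcal F)$ is the torsion pair with
$\mathcal T=\{F:R^1\rho_*F=0\}$, and $\rho_*$ vanishes on $\mathcal F$. We
restrict to objects with complete support. They correspond to the modules
which are coherent over $\OO_{\PP^1}$.

The module attached to $F$ consists of $E=R\pi_*F$ and
$E_{ij}=R\pi_*F(-D_{ij})$, where $E_{i0}=E$ and $E_{iw_i}=E(-x_i)$. Extend
the indices to all $j\in\ZZ$ by $D_{i,j+w_i}=D_{ij}+\pi^*x_i$ and
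$\mu_{i,j+w_i}=\mu_{ij}$. Comparing orders along the exceptional curves,
one finds that near $x_i$ the sections of $\OO(D_{ij}-D_{ij'})$ are
generated by the functions
$$t^l\,g(u)\prod_{j<h\le j'-lw_i}(u-\mu_{ih}),\qquad l\in\ZZ,\quad
g\in\CC[u],$$
an empty product being $1$. So a module without $\OO_{\PP^1}$-torsion is
the same as a bundle $E$ with a field $\phi:E\to E\otimes K(S)$ and chains
\begin{equation}\label{chain}
E=E_{i0}\supset\dots\supset E_{iw_i}=E(-x_i),\qquad
(u-\mu_{ij})E_{i,j-1}\subset E_{ij},
\end{equation}
where $\phi=u\,dt/t$. Over $U$ this is the usual spectral correspondence.
The class $[F]$ is determined by $[F]\cdot\sigma_\infty=0$,
$[F]\cdot f=\operatorname{rk}E$ and
$[F]\cdot e_{ij}=\chi(E_{i,j-1})-\chi(E_{ij})$. Hence for a torsion-free
module, $\deg$ is the parabolic degree with weight $\tau_{ij}$ on
$E_{i,j-1}/E_{ij}$. For a module of finite length concentrated at $x_i$,
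with $v_j$ the length of $E_{ij}$, it is
\begin{equation}\label{fin}
(1+\tau_{i1}-\tau_{iw_i})v_0+\sum_{0<j<w_i}(\tau_{i,j+1}-\tau_{ij})v_j\ge0.
\end{equation}

\emph{Sheaves and modules.} If $0\ne F\in\mathcal F$, then $F[1]$ is a
module of finite length with $E=R^1\pi_*F\neq0$. So $\deg F<0$ by
(\ref{fin}). Call a sheaf or a module semistable if it has degree $0$ and
all its subobjects have degree $\le0$. A semistable sheaf has no nonzero
quotient in $\mathcal F$, and a semistable module has no nonzero submodule
in $\mathcal F[1]$. So both lie in $\mathcal T$.

Let $F\in\mathcal T$. A submodule of $F$ is a sheaf mapping to $F$ with
kernel in $\mathcal F$, so its degree is at most that of its image. A
subsheaf of $F$ has degree at most that of its $\mathcal T$-part, which is
a submodule. Thus the semistable sheaves and the semistable modules form
the same abelian category. The stable objects on both sides are its simple
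objects.

\emph{Modules and Higgs bundles.} A stable module of class $\gamma$ is
torsion-free, because modules of finite length have nonnegative degree.
Take a maximal interval $j_0<j\le j_1$ on which $\tau_{ij}$ is constant,
and put
\begin{equation}\label{min}
E'_{ij}=\prod_{j_0<h\le j}(u-\mu_{ih})\,E_{ij_0}+E_{ij_1}\subset E_{ij}
\qquad(j_0<j<j_1).
\end{equation}
These sheaves satisfy (\ref{chain}) and define a submodule. By (\ref{fin})
it has degree $0$, so $E'_{ij}=E_{ij}$. Therefore the successive products
of the factors $u-\mu_{ih}$ on the graded piece $E_{ij_0}/E_{ij_1}$ drop
rank by the numbers $m_{ih}$. This says that the residue has the Jordan
form required for type $C$. Invariant subbundles give submodules, so the
Higgs bundle is stable.

Conversely, given a stable Higgs bundle of type $C$, refine its flags by
(\ref{min}). We obtain a module of class $\gamma$ and degree $0$. A
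submodule of rank between $1$ and $n-1$ has degree at most that of its
saturation, which is negative. A submodule of rank $n$ and degree $0$
contains, by (\ref{fin}), all the terms $E_{ij_0}$ and $E_{ij_1}$, and
these generate the module. So the module is stable.
\end{proof}

\subsection{Linearity of the space of spectral curves}\label{slin}
In this section we prove Lemma~\ref{line}. The first proposition is the
analogue for sheaves of the dimension count of \cite{OS}. Its two halves
follow arguments which go back to Mukai \cite{Mu} and Laumon \cite{La}.

\begin{prop}\label{count}
Let $\beta$ be the class of a $\theta$-stable sheaf, with $\beta^2=2p-2$.
Then the supports of the $\theta$-stable sheaves of class $\beta$ include a
constructible subset of $|\beta|$ of dimension at least $p$.
\end{prop}

\begin{proof}
For such a sheaf $F$, the spaces $\Ext^l(F,F)$ have dimensions $1,2p,1$. By
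Serre duality, the form $\tr(v\circ v')$ on $\Ext^1(F,F)$ is nondegenerate.
Let $F_R$ be a deformation of $F$ over $R=\CC[\epsilon]/(\epsilon^l)$. Then
$R\Hom(F_R,F_R)$ is represented by a complex $R\to R^{2p}\to R$. The first
differential vanishes because $\Hom(F_R,F_R)$ contains $R$, and the second
vanishes by duality. So $\Ext^1$ commutes with base change. By the
$T^1$-lifting theorem \cite{Kw}, which applies in exactly this situation,
the deformations of $F$ are unobstructed.

Simple sheaves form an algebraic space \cite{AK}. Stability is an open
condition in it. Indeed, there are finitely many effective classes of
bounded degree, so destabilizing pure quotients have bounded Euler
characteristic and are parametrized by finitely many proper Quot schemes.
We thus obtain a family of $\theta$-stable sheaves over a smooth variety
$B$ of dimension $2p$, with bijective Kodaira-Spencer maps $\kappa$. Taking
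supports gives a morphism $B\to|\beta|$. It suffices to show that a smooth
irreducible subvariety $B'$ of a fibre is generically isotropic, for then
the fibres have dimension at most $p$.

Let $\Gamma$ be the reduced curve which supports the sheaves over $B'$, and
$\widetilde\Gamma$ its normalization. Any coherent sheaf on $X\times B'$
supported on $\Gamma\times B'$ is flat over a dense open subset of $B'$.
There it defines the bilinear form $\tr(\kappa(v)\circ\kappa(v'))$ on
tangent vectors. This form is generically additive in short exact
sequences, because the Kodaira-Spencer classes respect the filtration and
the trace is additive on filtered objects. It vanishes for direct images
from $\widetilde\Gamma\times B'$, because the product then comes from an
$\Ext^2$ group on a smooth curve. By d\'evissage, these direct images
generate the Grothendieck group of sheaves supported on $\Gamma\times B'$.
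So the form vanishes generically for our family.
\end{proof}

The next proposition is the reflection argument familiar from the theory of
sheaves on K3 surfaces.

\begin{prop}\label{refl}
Let $N\subset Y$ be a $(-2)$-curve with $\theta\cdot N\notin\ZZ$. There is
a class $\theta'$ such that, for every $\beta$, the supports of the
$\theta'$-stable sheaves of class $\beta+(\beta\cdot N)N$ are obtained from
those of the $\theta$-stable sheaves of class $\beta$ by adding
$(\beta\cdot N)N$.
\end{prop}

\begin{proof}
Write $\deg=\deg_\theta$. Choose $L=\OO_N(a)$ with $-1<\deg L<0$. The
spherical twist $\Phi$ in $L$ is an autoequivalence \cite{ST}, with
$\Phi L=L[-1]$ and triangles
$$R\Hom(L,F)\otimes L\to F\to\Phi F,\qquad
\Phi^{-1}F\to F\to R\Hom(F,L)^*\otimes L.$$
Both $\Phi$ and $\Phi^{-1}$ add $([F]\cdot N)N$ to the support. We have
$\deg\circ\,\Phi^{-1}=\deg_{\theta'}$ for $\theta'=\theta+(\deg L)N$.

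Let $F$ be $\theta$-stable. Nonzero subsheaves of $L$ have negative degree,
so $\Hom(F,L)=0$ and $\Ext^2(L,F)=0$. The image of the evaluation map
$\Hom(L,F)\otimes L\to F$ is a sum of sheaves $\OO_N(a')$ with $a'\ge a$.
None has $a'>a$, since it would have positive degree. Hence the kernel is a
sum of copies of $L$, and therefore zero. It follows that $F'=\Phi F$ is a
sheaf. Moreover $\Hom(L,F')=\Hom(L[1],F)=0$.

For any sheaf $M$, the complex $\Phi^{-1}M$ lies in degrees $-1,0,1$, and
$H^{-1}(\Phi^{-1}M)=\Hom(L,M)\otimes L$. The sheaf $H^1(\Phi^{-1}M)$ is the
cokernel of $M\to\Hom(M,L)^*\otimes L$. It is a quotient of a sum of copies
of $L$ and has no nonzero map to $L$, so its degree is positive unless it
is zero.

Now let $M\subset F'$. Then $H^{-1}(\Phi^{-1}M)=0$. The map
$H^0(\Phi^{-1}M)\to F$ has kernel $J=H^{-1}(\Phi^{-1}(F'/M))$, a sum of
copies of $L$. If $I$ denotes its image, then
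$$\deg_{\theta'}M=\deg J+\deg I-\deg H^1(\Phi^{-1}M)\le0.$$
Equality forces $J=H^1(\Phi^{-1}M)=0$ and $I\in\{0,F\}$, that is,
$M\in\{0,F'\}$. So $F'$ is $\theta'$-stable.

For the converse, note that $\deg_{\theta'}\OO_N(a-1)=-\deg L-1$ lies in
$(-1,0)$. So the same construction takes $\theta'$-stable sheaves to
$(\theta-N)$-stable ones. Tensoring these with $\OO_X(-N)$ gives
$\theta$-stable sheaves.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{line}]
By Proposition~\ref{spec} there is a $\vartheta$-stable sheaf of class
$\gamma$. Suppose more generally that $F$ is $\theta$-stable of class
$\beta$, with $\beta^2=2p-2\ge0$, and that $\beta$ is not nef. Then $\beta$
is negative on a component $N$ of the support. By adjunction, $N$ is a
$(-2)$-curve in $Y$. If $\theta\cdot N$ were an integer, some $\OO_N(a)$
would be $\theta$-stable. As $\chi(\OO_N(a),F)>0$, there would be a nonzero
map between it and $F$, so $\beta=N$. This is impossible. Hence
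Proposition~\ref{refl} applies, and it lowers the degree of $\beta$ with
respect to an ample class.

After finitely many steps we reach a nef class $\beta$, which is the class
of a $\theta$-stable sheaf for some $\theta$. It has $\beta^2=2p-2$, and it
is primitive if $\gamma$ is. There is an effective divisor $N_0\subset Y$
such that adding $N_0$ turns the supports of $\theta$-stable sheaves of
class $\beta$ into supports of $\vartheta$-stable sheaves of class
$\gamma$.

We claim that $\dim|\beta|=p$. For a nonzero effective divisor
$Z\subset Y$, the sequence $0\to\OO_X\to\OO_X(Z)\to\omega_Z\to0$ gives
\begin{equation}\label{rr}
\dim|Z|=h^1(\OO_Z)=h^0(\OO_Z)+Z^2/2.
\end{equation}
If $p\ge2$, then $\beta$ is nef and big. So $H^1(X,\OO(-\beta))=0$ and
$h^0(\OO_Z)=1$ for $Z\in|\beta|$, which proves the claim. If $p=1$, write
$|\beta|=|M|+Z$ with fixed part $Z\subset Y$. The classes $\beta$ and $M$
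are nef and $\beta^2=0$, so $\beta\cdot M=M^2=Z^2=0$. By (\ref{rr}), a
nonzero $Z$ would move. Hence $Z=0$, and $\beta$ is a multiple of the fibre
class of a fibration $X\to\PP^1$. Since $\beta$ is primitive,
$\dim|\beta|=1$.

By Proposition~\ref{count}, the supports of $\theta$-stable sheaves include
a dense open subset of $|\beta|$. Let $y$ be the fibre coordinate over $U$.
As $\beta\cdot\sigma_\infty=0$, the sections of $\OO(\beta)$ are
polynomials in $y$ of degree at most $n_0=\beta\cdot f$, with coefficients
regular on $U$ and constant coefficient of $y^{n_0}$. The monic ones form
an affine space $P_0+\mathcal Q$ of dimension $p$. We choose $P_0$ in the
open subset just found. Let $P_1$ be the monic equation of $N_0$ over $U$.
By Proposition~\ref{spec}, for each $Q_0\in\mathcal Q$ and all but finitely
many $c$, the polynomial $P_1(P_0+cQ_0)$ is the characteristic polynomial
of a stable Higgs bundle of type $C$.

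Choose $x_0\in U$ and $Q_0\in\mathcal Q$ with $Q_0(x_0,y)\ne0$. We take
$P=(P_1P_0)(x_0,y)$, $Q=(P_1Q_0)(x_0,y)$ and $b=n_0-\deg_yQ_0(x_0,y)$. The
trace of a Higgs field of type $C$ is a logarithmic form on $\PP^1$ with
prescribed residues, so it does not depend on $c$. Hence $b\ge2$.

Finally, let $p\ge2$ and suppose that every such choice gives $b=6$. Then
for each $x_0$ the polynomials $Q_0(x_0,y)$ span a space of dimension at
most one. So $\mathcal Q$ has a basis $g_1Q_0,\dots,g_pQ_0$, where the
$g_l$ are rational functions on $\PP^1$. The rational map $X\to\PP^p$
defined by $|\beta|$ is $(P_0/Q_0:g_1:\dots:g_p)$. Its image is a
nondegenerate surface, and so has degree at least $p-1$. The map itself has
degree at least $6$, because $P_0/Q_0$ has a pole of order $6$ at
$y=\infty$. As $\beta$ is nef, this gives $2p-2=\beta^2\ge6(p-1)$, which is
absurd.
\end{proof}

\begin{thebibliography}{LLM2}

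\bibitem[ALS]{ALS} D. Alessandrini, G.-S. Lee, F. Schaffhauser,
\emph{Hitchin components for orbifolds}, J. Eur. Math. Soc. 25 (2023).

\bibitem[AK]{AK} A. Altman, S. Kleiman, \emph{Compactifying the Picard
scheme}, Adv. Math. 35 (1980), 50--112.

\bibitem[BH]{BH} F. Beukers, G. Heckman, \emph{Monodromy for the
hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989), 325--354.

\bibitem[BGG]{BGG} T. Burness, S. Gerhardt, R. Guralnick,
\emph{Topological generation of simple algebraic groups}, arXiv preprint
(2021).

\bibitem[CB]{CB} W. Crawley-Boevey, \emph{Indecomposable parabolic bundles
and the existence of matrices in prescribed conjugacy class closures with
product equal to the identity}, Publ. Math. IH\'ES 100 (2004), 171--207.

\bibitem[CBH]{CBH} W. Crawley-Boevey, A. Hubery, \emph{The Deligne-Simpson
problem}, arXiv:2509.11998.

\bibitem[CBS]{CBS} W. Crawley-Boevey, P. Shaw, \emph{Multiplicative
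preprojective algebras, middle convolution and the Deligne-Simpson
problem}, Adv. Math. 201 (2006), 180--208.

\bibitem[DDP]{DDP} D.-E. Diaconescu, R. Donagi, T. Pantev, \emph{BPS
states, torus links and wild character varieties}, arXiv:1704.07412.

\bibitem[DTZ]{DTZ} L. Di Martino, M. C. Tamburini, A. Zalesskii, \emph{On
Hurwitz groups of low rank}, Comm. Algebra 28 (2000), 5383--5404.

\bibitem[Ka]{Ka} N. Katz, \emph{Exponential sums and differential
equations}, Ann. of Math. Studies 124, Princeton University Press, 1990.

\bibitem[Kw]{Kw} Y. Kawamata, \emph{Unobstructed deformations. A remark on
a paper of Z. Ran}, J. Algebraic Geom. 1 (1992), 183--190.

\bibitem[LLM1]{LLM1} M. Larsen, A. Lubotzky, C. Marion, \emph{Deformation
theory and finite simple quotients of triangle groups I}, J. Eur. Math.
Soc. 16 (2014), 1349--1375.

\bibitem[LLM2]{LLM2} M. Larsen, A. Lubotzky, C. Marion, \emph{Deformation
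theory and finite simple quotients of triangle groups II}, Groups Geom.
Dyn. 8 (2014), 811--836.

\bibitem[La]{La} G. Laumon, \emph{Un analogue global du c\^one nilpotent},
Duke Math. J. 57 (1988), 647--671.

\bibitem[LL]{LL} J. C. Lee, S. Lee, \emph{Relative spectral correspondence
for parabolic Higgs bundles and Deligne-Simpson problem},
arXiv:2509.08527.

\bibitem[Ma]{Ma} B. Martin, \emph{Reductive subgroups of reductive groups
in nonzero characteristic}, J. Algebra 262 (2003), 265--286.

\bibitem[Mu]{Mu} S. Mukai, \emph{Symplectic structure of the moduli space
of sheaves on an abelian or K3 surface}, Invent. Math. 77 (1984),
101--116.

\bibitem[OS]{OS} A. Oblomkov, E. Stoica, \emph{Finite dimensional
representations of the double affine Hecke algebra of rank 1}, J. Pure
Appl. Algebra 213 (2009), 766--771.

\bibitem[Ra]{Ra} E. Rains, \emph{Generalized Hitchin systems on rational
surfaces}, arXiv:1307.4033.

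\bibitem[Sc]{Sc} L. Scott, \emph{Matrices and cohomology}, Ann. of Math.
105 (1977), 473--492.

\bibitem[ST]{ST} P. Seidel, R. Thomas, \emph{Braid group actions on derived
categories of coherent sheaves}, Duke Math. J. 108 (2001), 37--108.

\bibitem[Sh]{Sh} C. Shu, \emph{The tame Deligne-Simpson problem},
arXiv:2509.11841.

\bibitem[Sh2]{Sh2} C. Shu, \emph{The irreducibility of tame character
varieties}, arXiv:2611.33976.

\bibitem[Si1]{Si1} C. Simpson, \emph{Harmonic bundles on noncompact
curves}, J. Amer. Math. Soc. 3 (1990), 713--770.

\bibitem[Si2]{Si2} C. Simpson, \emph{Products of matrices}, Canadian Math.
Soc. Conf. Proc. 12 (1992), 157--185.

\bibitem[TV]{TV} M. C. Tamburini, M. Vsemirnov, \emph{Irreducible
$(2,3,7)$-subgroups of $PGL_n(F)$, $n\le7$}, J. Algebra 300 (2006),
339--362.

\bibitem[VdB]{VdB} M. Van den Bergh, \emph{Three-dimensional flops and
noncommutative rings}, Duke Math. J. 122 (2004), 423--455.

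\bibitem[Vi]{Vi} E. Vinberg, \emph{On invariants of a set of matrices},
J. Lie Theory 6 (1996), 249--269.

\end{thebibliography}
\end{document}
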